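\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Fp}{\overline{\mathbb F}_p}

\title{Geometric local systems on generic curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on the generic curve of genus $g$ in characteristic $p$, every irreducible $\ell$-adic local system of geometric origin and rank less than $2\sqrt{g+2}$ has finite monodromy. More generally, a curve carrying one of rank $r$ with infinite monodromy has at most $2g-5+\lfloor r^2/4\rfloor$ moduli. We deduce a uniform statement for abelian schemes on curves over finite fields.
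\end{abstract}

\maketitle

\section{Introduction}

Fix distinct primes $p$ and $\ell$ and an algebraically closed field $k$ of characteristic $p$. All curves are smooth, projective and geometrically connected of genus at least $2$, and local systems have $\Ql$-coefficients.

Landesman and Litt's solution to Prill's problem \cite{LLprill} rests on the following principle: Hodge-theoretic structure which persists as a complex curve varies in moduli produces a vector bundle that is not generically globally generated. In \cite{LL} they use this principle to prove that, on a very general complex curve of genus $g$, local systems of geometric origin and rank less than $2\sqrt{g+1}$ have finite monodromy. Curves over $\Fp$ behave in the opposite way. By work of Drinfeld and Lafforgue \cite{Drinfeld,Lafforgue}, every one of them carries infinitely many rank two local systems of geometric origin with infinite monodromy. This raises the following question.

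\begin{question}\label{q}
Does the generic curve in characteristic $p$ carry local systems of geometric origin with small rank and infinite monodromy? More generally, how many moduli can a curve carrying such a local system have?
\end{question}

The complex theorem does not answer this, because a local system of geometric origin need not remain so when the curve is lifted to characteristic zero. The closest earlier result we know is due to Lam \cite{LamMaeda}. Using the Goren--Oort stratification, he shows that only finitely many genus $2$ curves over $\Fp$ carry nontrivial local systems pulled back from a fixed quaternionic Shimura variety, assuming that $p$ is inert in the underlying totally real field and splits the quaternion algebra.

For a curve $Y$ over $k$, let $\tau(Y)$ be the dimension of the closure of $[Y]$ in $M_{g,\mathbb F_p}$. Thus $\tau(Y)=0$ when $Y$ is defined over $\Fp$. We call $Y$ \emph{generic} if $\tau(Y)=3g-3$; if $k$ is uncountable, a very general curve is generic. An irreducible local system on $Y$ is \emph{arithmetic} if its isomorphism class has finite orbit under $\operatorname{Gal}(\overline K/K)$, for some finitely generated field of definition $K$ of $Y$. It is \emph{of geometric origin} if, on a dense open $U\subset Y$, it is a subquotient of $R^if_*\Ql$ for a smooth proper $f\colon X\to U$. Geometric origin implies arithmeticity, since $f$ descends to a finitely generated field whose Galois group permutes the finitely many irreducible subquotients.

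\begin{theorem}\label{main}
Let $Y$ be a curve of genus $g$ over $k$ carrying an irreducible arithmetic local system of rank $r$ with infinite monodromy. Then
\[
\tau(Y)\le 2g-5+\lfloor r^2/4\rfloor .
\]
In particular, if $Y$ is generic then $r\ge 2\sqrt{g+2}$.
\end{theorem}

There is no restriction on $p$ or on the local system's trace field.

\begin{corollary}\label{abelian}
On a generic curve of genus $g$ over $k$, every abelian scheme of relative dimension less than $\sqrt{g+2}$ becomes isogenous to a constant one on a finite \'etale cover.
\end{corollary}

The isogeny is necessary, as one sees by pulling back a Moret-Bailly pencil of supersingular surfaces from $\mathbb P^1$. We also obtain a statement about curves over finite fields. It is not a formal consequence of Theorem~\ref{main}, because abelian schemes of fixed dimension on a curve do not form a bounded family in characteristic $p$.

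\begin{theorem}\label{uniform}
Fix $g\geq 2$ and $h,r\ge1$. Consider the curves of genus $g$ over $\Fp$ which carry an abelian scheme $A$ of relative dimension $h$ such that $V_\ell(A)\otimes\Ql$ has an irreducible summand of rank at most $r$ with infinite monodromy. Their Zariski closure in $M_{g,\Fp}$ has dimension at most $2g-5+\lfloor r^2/4\rfloor$.
\end{theorem}

For $g=r=2$ this is a finiteness theorem like Lam's, with no Shimura variety and no hypothesis at $p$. For any $r<2\sqrt{g+2}$ and any $h$, it says that on a general curve over a finite field, a rank $r$ local system with infinite monodromy cannot be realized in an abelian scheme of dimension $h$. This is in the direction of the function field Maeda conjecture discussed in \cite{LamMaeda}.

To prove Theorem~\ref{main}, we replace Hodge filtrations by the Harder--Narasimhan filtrations of Frobenius pullbacks. The failure of generic global generation again forces large rank. It follows that, over a suitable \emph{imperfect} field of definition of a curve with many moduli, semistable bundles of small rank and degree zero are strongly semistable. Using this, we show that $F$-isocrystals of small rank on a family of such curves have constant Newton polygon along a general fiber. Applied to the crystalline companions of the local system, this gives finite monodromy.

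\begin{remark}
For $r=2$ and $p$ odd, the bound $2g-4$ is attained in every genus. Let $C\colon y^2=f(x)$ be a genus $2$ curve over $\Fp$, with $\deg f=6$. Drinfeld's count \cite{Drinfeld} gives an irreducible rank two arithmetic local system on $C$ with infinite monodromy, which we twist to have trivial determinant. The hyperelliptic involution fixes every $\mathrm{SL}_2$-character of a genus $2$ surface group \cite{Goldman}. So the local system descends to $\mathbb P^1$ with orbifold points of order $2$ at the roots of $f$. It then pulls back to each curve $y^2=f(x)u(x)$ with $\deg u=2g-4$.
\end{remark}

\begin{remark}
We do not claim that the bound is optimal for large $r$. The Kodaira--Parshin construction gives examples on the generic curve of rank at least exponential in $g$, so some bound on $r$ is needed. We do not treat punctured curves.
\end{remark}

\section{The Proof of Theorem~\ref{main}}

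We work in the following setting until Lemma~\ref{spread}, which reduces the theorem to it.

\begin{notation}\label{setup}
Let $B$ be a smooth affine geometrically connected variety of dimension $\tau$ over $\mathbb F_q$, with function field $\kappa$. Let $\pi\colon\mathscr Y\to B$ be a family of genus $g$ curves whose Kodaira--Spencer map is injective at the generic point. Write $Y_\kappa$ for the generic fiber, $T$ for its tangent bundle over $\kappa$, and $\mathscr T=T_{\mathscr Y/\mathbb F_q}|_{Y_\kappa}$. There is an exact sequence
\[
0\to T\to\mathscr T\to \mathscr O_{Y_\kappa}^{\oplus\tau}\to0 .
\]
Its connecting map is the Kodaira--Spencer map, so $H^0(\mathscr T)=0$. Let $r$ be a positive integer with
\begin{equation}\label{small}
\lfloor r^2/4\rfloor\le\tau-2g+4 .
\end{equation}
\end{notation}

Suppose that $\tau=3g-3$ and that a map $\mathscr T\to W$ to a vector bundle is nonzero on $T$. Then $H^1(T)\to H^1(W)$ vanishes, so by Serre duality $W^\vee\otimes\omega$ is not generically globally generated. This is the condition appearing in Prill's problem. The next lemma is a variant of the rank bound for such bundles in \cite{LL}.

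\begin{lemma}\label{rank}
If $\mathscr A$ is a nonzero locally free quotient of $\mathscr T$ with $H^0(\mathscr A)=0$, then
\[
\rk\mathscr A+\deg\mathscr A\ge\tau-2g+3 .
\]
\end{lemma}

\begin{proof}
The map $T\to\mathscr A$ is nonzero, as otherwise $\mathscr A$ would be globally generated. So it is injective. Its cokernel $\mathscr G$ is a quotient of $\mathscr O^{\oplus\tau}$, with kernel isomorphic to $\ker(\mathscr T\to\mathscr A)$. This kernel has no sections because $H^0(\mathscr T)=0$. Hence $h^0(\mathscr G)\ge\tau$.

Since $\mathscr G$ is globally generated, it contains a trivial subsheaf of the same rank, with quotient of length $\deg\mathscr G$. Therefore
\[
\tau\le h^0(\mathscr G)\le\rk\mathscr G+\deg\mathscr G=(\rk\mathscr A-1)+(\deg\mathscr A+2g-2).\qedhere
\]
\end{proof}

Let $F$ denote the absolute Frobenius. A bundle $V$ is \emph{strongly semistable} if $F^{n*}V$ is semistable for all $n\geq 0$. We use two standard facts \cite[Theorems 2.7 and 6.1]{Langer}. For any $V$, the Harder--Narasimhan quotients of $F^{n*}V$ are strongly semistable for $n\gg0$. Tensor products of strongly semistable bundles are strongly semistable. Both hold over $\kappa$, since Harder--Narasimhan filtrations are compatible with field extension.

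The next proof combines the deformation-theoretic argument of \cite{BHH,LL} with Cartier descent, used as in \cite{MR}.

\begin{proposition}\label{strong}
In Notation~\ref{setup}, let $V$ be a vector bundle of rank $r$ and degree zero on $Y_\kappa$. Then:
\begin{enumerate}
\item the Harder--Narasimhan quotients of $V$ are strongly semistable;
\item every connection $V\to V\otimes\mathscr T^\vee$ preserves the Harder--Narasimhan filtration.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that (2) holds for any $V$ satisfying (1). Let $V'$ be a proper nonzero step of the filtration, and put $W=\mathscr Hom(V',V/V')$. Then $W$ is an iterated extension of semistable bundles of negative slope, so all its nonzero subsheaves have negative degree. Moreover
\[
\rk W\le\lfloor r^2/4\rfloor,\qquad \deg W=-r\deg V'\le-2 .
\]
If $V'$ is not horizontal, the second fundamental form $\mathscr T\to W$ has nonzero image $\mathscr A$, and $H^0(\mathscr A)=0$. Either $\rk\mathscr A=\rk W$ and $\deg\mathscr A\le-2$, or $\rk\mathscr A<\rk W$ and $\deg\mathscr A\le-1$. In both cases \eqref{small} gives
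\[
\rk\mathscr A+\deg\mathscr A\le\lfloor r^2/4\rfloor-2\le\tau-2g+2,
\]
contradicting Lemma~\ref{rank}.

It remains to prove (1). Let $n\ge0$ be minimal such that $F^{n*}V$ satisfies (1), and suppose $n\ge1$. Put $U=F^{(n-1)*}V$. The canonical connection on $F^*U$ is defined along all of $\mathscr T$, not only along $T$. By the previous paragraph, it preserves the Harder--Narasimhan filtration of $F^*U$. Since $Y_\kappa$ is a localization of the smooth $\mathbb F_q$-variety $\mathscr Y$, Cartier descent shows that this filtration is pulled back from a filtration of $U$. The graded pieces of the latter have strongly semistable Frobenius pullbacks. So they are themselves strongly semistable, and their slopes decrease. Thus $U$ satisfies (1), contradicting the minimality of $n$.
\end{proof}

\begin{remark}
It is essential not to pass to $\overline\kappa$. Over an algebraically closed field, every curve carries a semistable rank two bundle with unstable Frobenius pullback \cite{LP}.
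\end{remark}

We next recall Langton's procedure \cite{Langton} for bundles with connection. It is known in greater generality \cite{LangerLie}, and was applied to isocrystals in \cite{ES}. We include the short proof. A bar denotes reduction modulo a uniformizer.

\begin{lemma}\label{langton}
Let $R$ be a complete discrete valuation ring of characteristic zero with uniformizer $\varpi$. Let $H_0$ be a vector bundle with $R$-linear connection on a curve over $R$. As long as $\overline H_n$ has a horizontal subbundle of positive degree, let $V_n\subset\overline H_n$ be the largest horizontal subbundle of maximal slope, and let $H_{n+1}\subset H_n$ be its preimage. This process terminates.
\end{lemma}

\begin{proof}
Suppose not, and put $G_n=\overline H_n/V_n=H_n/H_{n+1}$. There are horizontal exact sequences
\[
0\to G_n\xrightarrow{\ \varpi\ }\overline H_{n+1}\to V_n\to0 .
\]
Every nonzero horizontal subsheaf of $G_n$ has slope less than $\mu(V_n)$. Hence $\mu(V_{n+1})\le\mu(V_n)$, with equality only if $V_{n+1}$ injects into $V_n$. These slopes are positive and have bounded denominators. So for some $N$, the map $V_{n+1}\to V_n$ is an isomorphism for all $n\ge N$, and hence so is $\varpi\colon G_n\to G_{n+1}$.

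It follows that the sheaves $H_N/H_{N+i}$ form a compatible system of vector bundles modulo $\varpi^i$. By Grothendieck's existence theorem, they come from a quotient bundle of $H_N$. Its kernel $\bigcap_nH_n$ is a horizontal subbundle lifting $V_N$, so it has positive degree. But a bundle with connection on a curve in characteristic zero has degree zero.
\end{proof}

Let $L/\mathbb Q_p$ be a finite extension with uniformizer $\varpi$ and residue field $\mathbb F_q$, and let $F_q$ be the $q$-power Frobenius. An \emph{$F$-isocrystal} on $\mathscr Y$ is a convergent isocrystal $\mathscr E$ over $L$ with an isomorphism $\Phi\colon F_q^*\mathscr E\to\mathscr E$.

As $B$ is affine and $\mathscr M_g$ is smooth, $\pi$ lifts to a family of curves $\mathfrak Y\to\mathfrak B$ of smooth formal $W(\mathbb F_q)$-schemes. We base change this lift to $\mathscr O_L$. Then $\mathscr E$ is a coherent $\mathscr O_{\mathfrak Y}[1/p]$-module with integrable connection $\nabla$, defined in all directions on $\mathfrak Y$. A \emph{lattice} is a $\nabla$-stable locally free $\mathscr O_{\mathfrak Y}$-submodule $H$ of finite rank with $H[1/p]=\mathscr E$. We need three properties of lattices.

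\begin{enumerate}
\item[(a)] \emph{After shrinking $B$, a lattice exists.} In local coordinates, convergence implies that the operators $\nabla^I$ tend to zero. So any coherent integral model of $\mathscr E$ generates a coherent $\nabla$-stable one. The double dual of the latter is $\nabla$-stable. It is locally free along $Y_\kappa$, where the local rings of $\mathfrak Y$ are regular of dimension at most $2$. As $\pi$ is proper, it is locally free over a dense open of $B$.

\item[(b)] \emph{If $H$ is a lattice, so is $\Phi H:=\Phi(F_q^*H)$, and its reduction is isomorphic to $F_q^*\overline H$.} Choose local lifts of $F_q$ over $W(\mathbb F_q)$. Two such lifts $F_1,F_2$ agree modulo $p$. The corresponding pullbacks are glued by the convergent series $\sum_I\frac{(F_1^*t-F_2^*t)^I}{I!}\otimes\nabla^I$. Since $p^{|I|}/I!\in p\mathbb Z_p$ for $I\ne0$, this gluing preserves lattices and is the identity modulo $p$.

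\item[(c)] \emph{The bundle $\overline H|_{Y_\kappa}$ has degree zero.} Let $R$ be the completed local ring of $\mathfrak B$ at the generic point of $B$. It is a discrete valuation ring with uniformizer $\varpi$ and residue field $\kappa$. The restriction of $H$ over $R$ algebraizes to a bundle with connection on a curve over $R$, and this has degree zero on the generic fiber.
\end{enumerate}

\begin{proposition}\label{newton}
In Notation~\ref{setup}, let $\mathscr E$ be an $F$-isocrystal of rank $r$ on $\mathscr Y$. Then the Newton polygon of $\mathscr E$ is constant on $\pi^{-1}(U)$ for some dense open $U\subset B$.
\end{proposition}

\begin{proof}
We shrink $B$ freely, and first find a lattice whose reduction is semistable on $Y_\kappa$. Start with any lattice $H$. If $\overline H|_{Y_\kappa}$ is unstable, its maximal destabilizing subbundle is horizontal in all directions, by Proposition~\ref{strong}(2). After shrinking $B$, it extends to a horizontal subbundle of $\overline H$, whose preimage in $H$ is again a lattice. Over the ring $R$ of (c), this is one step of the process in Lemma~\ref{langton}. So after finitely many steps we reach a lattice $H$ with $\overline H|_{Y_\kappa}$ semistable. By Proposition~\ref{strong}(1), this bundle is strongly semistable.

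Fix $n\ge1$ and $1\le j\le r$. Let $a(j,n)$ be the largest integer $a$ with
\[
\textstyle\bigwedge^j\Phi^nH\subset\varpi^a\bigwedge^jH .
\]
Dividing this inclusion by $\varpi^{a(j,n)}$ and using (b), we obtain a nonzero map
\[
\textstyle\psi\colon\bigwedge^jF_q^{n*}\overline H\to\bigwedge^j\overline H .
\]
On $Y_\kappa$, the source and target are quotients of degree zero of tensor powers of strongly semistable bundles of degree zero. So both are semistable of degree zero, and $\psi$ has locally free cokernel there. In particular, $\psi$ is nonzero at every point $x\in Y_\kappa$.

Pull $(H,\Phi)$ back to the perfect closure of the residue field of $x$. We have just shown that the least $\varpi$-adic valuation of a $j\times j$ minor of $\Phi^n$ is $a(j,n)$, independently of $x$. Up to normalization, the sum of the $j$ smallest Newton slopes at $x$ is the limit of this valuation divided by $n$ \cite[\S1.4]{Katz}. Hence the Newton polygon is constant on $Y_\kappa$.

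By the Grothendieck--Katz specialization theorem \cite[\S2.3]{Katz}, the locus in $\mathscr Y$ where the Newton polygon differs from the generic one is closed. It misses $Y_\kappa$, so its image under the proper map $\pi$ is a proper closed subset of $B$.
\end{proof}

We now pass to $\ell$-adic sheaves. The point of the next lemma is that we may arrange for the Kodaira--Spencer map to be injective, because \'etale sheaves do not see purely inseparable extensions.

\begin{lemma}\label{spread}
Let $\mathbb L$ be an irreducible arithmetic local system on a curve $Y$ over $k$. There is a family $\mathscr Y\to B$ as in Notation~\ref{setup}, with $\dim B=\tau(Y)$, and a lisse sheaf $\mathscr L$ on $\mathscr Y$ with the following property. The restriction of $\mathscr L$ to each geometric fiber is irreducible, with the same rank and monodromy group as $\mathbb L$.
\end{lemma}

\begin{proof}
Write $\mathbb L$ as a representation $\rho\colon\pi_1(Y)\to\mathrm{GL}_r(\mathscr O_\Lambda)$, with $\Lambda/\mathbb Q_\ell$ finite. Let $Y'\to Y$ be the Galois \'etale cover defined by the residual representation. Fix $m\ge3$ prime to $p$. Spread out $Y'\to Y$, a point of $Y'$, and a level $m$ structure on $Y$ to families $\mathscr Y_0'\to\mathscr Y_0\to B_0$. Here $B_0$ is smooth and connected over $\mathbb F_p$, and we take its function field large enough that its absolute Galois group fixes the class of $\rho$.

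By the homotopy exact sequence \cite[X, 1.4]{SGA1}, the fundamental group of every geometric fiber has the same image $\Pi$ in $\pi_1(\mathscr Y_0)$. The section gives $\pi_1(\mathscr Y_0)=\Pi\rtimes\pi_1(B_0)$.

We claim that $\rho$ factors through $\Pi$. The kernel of $\pi_1(Y)\to\pi_1(\mathscr Y_0)$ equals the kernel of $\pi_1(Y')\to\pi_1(\mathscr Y_0')$. By \cite[XIII, 4.3 and 4.4]{SGA1}, the latter dies in the maximal pro-$\ell$ quotient of $\pi_1(Y')$. Since $\rho(\pi_1(Y'))$ is pro-$\ell$, the claim follows.

Now $\pi_1(B_0)$ fixes the class of $\rho$, so Schur's lemma gives a continuous homomorphism $\pi_1(B_0)\to\mathrm{PGL}_r(\Lambda)$. It lifts to $\mathrm{SL}_r(\Lambda)$ on an open subgroup, because $\mathrm{SL}_r(\Lambda)\to\mathrm{PGL}_r(\Lambda)$ is a local isomorphism. After replacing $B_0$ by a finite \'etale cover, $\rho$ therefore extends to a lisse sheaf on $\mathscr Y_0$. Its monodromy group on every geometric fiber is $\rho(\Pi)$.

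Let $Z$ be the closure of the image of $B_0$ in the fine moduli space of curves with level $m$ structure, so $\dim Z=\tau(Y)$. Choose a subvariety $B_1\subset B_0$ which is dominant and generically finite over $Z$. After shrinking, $B_1\to Z$ factors as $B_1\to B\to Z$, where the first map is finite, surjective and radicial, the second is \'etale, and $B$ is smooth and affine. Let $\mathscr Y\to B$ be the pullback of the universal curve. Its Kodaira--Spencer map is injective, since $B$ is unramified over $\mathscr M_g$. The map $\mathscr Y_0|_{B_1}\to\mathscr Y$ is a universal homeomorphism, so our lisse sheaf descends to $\mathscr Y$. Finally, take $\mathbb F_q$ to be the field of constants of $B$.
\end{proof}

The last ingredient is Deligne's companion conjecture. It is a theorem by work of Lafforgue, Deligne, Drinfeld, Abe, Abe--Esnault and Kedlaya. We use part (2) below in dimension greater than one, where it is due to Kedlaya.

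\begin{theorem}[{\cite[Theorem 0.1.1]{KedlayaII}, \cite[Theorem 3.3.1]{KedlayaI}}]\label{companions}
Let $\mathscr L$ be an irreducible lisse $\Ql$-sheaf with determinant of finite order on a smooth connected variety over a finite field of characteristic $p$.
\begin{enumerate}
\item The characteristic polynomials of Frobenius at closed points have coefficients in a single number field $E$. Their roots have absolute value $1$ at all archimedean places, and are units at all finite places not above $p$.
\item For each embedding $\iota\colon E\to\Qp$, there is an irreducible overconvergent $F$-isocrystal with $\Qp$-coefficients whose characteristic polynomials are the images of these under $\iota$.
\end{enumerate}
Moreover, an overconvergent $F$-isocrystal is determined up to semisimplification by its characteristic polynomials.
\end{theorem}

We can now finish. The passage from unit-root companions to finite monodromy follows Koshikawa \cite{Koshikawa}.

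\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathbb L$ be irreducible and arithmetic of rank $r$, and suppose \eqref{small} holds with $\tau=\tau(Y)$. We must show that $\mathbb L$ has finite monodromy. Take $\mathscr Y\to B$ and $\mathscr L$ from Lemma~\ref{spread}. After twisting by a character of $\operatorname{Gal}(\Fp/\mathbb F_q)$, we may assume $\det\mathscr L$ has finite order \cite[1.3.4]{WeilII}.

Theorem~\ref{companions} gives a number field $E$ and companions $\mathscr E_\iota$ of rank $r$ on $\mathscr Y$, one for each of the finitely many embeddings $\iota\colon E\to\Qp$. Each has coefficients in some finite extension $L$ of $\mathbb Q_p$. Extending $\mathbb F_q$ to the residue field of $L$ does not change Newton polygons, so Proposition~\ref{newton} applies. Hence there is a closed point $b\in B$ such that every $\mathscr E_\iota$ has constant Newton polygon on the fiber $Y_b$.

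The sheaf $\mathscr L|_{Y_b}$ is irreducible with determinant of finite order. By Theorem~\ref{companions} on $Y_b$, each $\mathscr E_\iota|_{Y_b}$ is irreducible. An $F$-isocrystal with constant Newton polygon has a filtration by convergent sub-$F$-isocrystals whose graded pieces each have a single slope \cite[Corollary 4.2]{KedlayaNotes}. Since $Y_b$ is proper, these subobjects are overconvergent. So $\mathscr E_\iota|_{Y_b}$ has only one slope, and this slope is zero because the determinant has finite order.

Thus every Frobenius eigenvalue of $\mathscr L|_{Y_b}$ is a unit at the places above $p$ as well. By Theorem~\ref{companions}(1) and Kronecker's theorem, it is a root of unity. Its degree over $\mathbb Q$ is at most $r[E:\mathbb Q]$, so only finitely many eigenvalues occur. By the Chebotarev density theorem, the trace of $\mathscr L|_{Y_b}$ takes finitely many values on $\pi_1(Y_b)$. An irreducible linear group with finitely many traces is finite, by Burnside's theorem. So $\mathscr L|_{Y_b}$ has finite monodromy, and hence so does $\mathbb L$.

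If $Y$ is generic, the inequality of the theorem reads $\lfloor r^2/4\rfloor\ge g+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{abelian}]
Let $A$ be such an abelian scheme. The local system $V_\ell(A)\otimes\Ql$ is semisimple \cite[3.4.13]{WeilII}. Its irreducible summands are of geometric origin and have rank less than $2\sqrt{g+2}$. By Theorem~\ref{main}, it is trivialized by a connected finite \'etale cover $X$ of the curve. All $\ell$-power torsion of $A$ is then rational over $k(X)$. By the Lang--N\'eron theorem, $A(k(X))$ is finitely generated modulo the points of the $k(X)/k$-trace. So the trace has full dimension, and the trace map is an isogeny.
\end{proof}

\section{The Proof of Theorem~\ref{uniform}}

Write $\omega_A$ for the Hodge bundle of an abelian scheme $A$. We need to bound its degree up to isogeny. Boundedness results of this kind are due to Lam \cite{LamBounded} and to Bakker, Shankar and Tsimerman \cite{BST}. We give a proof since we need a bound that is uniform in the curve.

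\begin{lemma}\label{height}
Every abelian scheme $A$ of relative dimension $h$ on a genus $g$ curve $Y$ over $\Fp$ is isogenous to one whose Hodge bundle has degree bounded in terms of $p$, $g$ and $h$.
\end{lemma}

\begin{proof}
Lift $Y$ to $W(\Fp)$. Let $(\mathscr E,\Phi)$ be the Dieudonn\'e $F$-isocrystal of $A$, which has rank $d=2h$; here $\Phi$ is defined using $F$. We use lattices as in the previous section. Call a lattice $H$ \emph{bounded} if $\mu_{\min}(\overline H)$ is bounded below in terms of $p$, $g$ and $h$. Since $\deg\overline H=0$, this is equivalent to an upper bound on $\mu_{\max}(\overline H)$. So duals of bounded lattices are bounded.

By Lemma~\ref{langton}, there is a lattice $H$ such that $\overline H$ has no horizontal subbundle of positive degree. A step of the Harder--Narasimhan filtration at which the slope drops by more than $2g-2$ is horizontal. So there is no such step, and $H$ is bounded.

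For any lattice $H$, let $H^+$ be the double dual of $H+\Phi H+\dots+\Phi^{d-1}H$. We make two observations.

First, if $H$ is bounded then so is $H^+$. Indeed, $\overline H$ is globally generated after twisting by a line bundle of bounded degree, so the same holds for $F^{i*}\overline H$ when $i<d$. The direct sum of these bundles maps generically onto the reduction of $H^+$.

Second, $\Phi H^+\subset H^+$; this is an argument of Zink \cite{Zink}. It suffices to check the inclusion over the local ring at the generic point of the special fiber. There, put $M_j=\sum_{i\le j}\Phi^iH$. The union $M$ of the $M_j$ is finitely generated, because $\Phi$ preserves the Dieudonn\'e crystal of $A$. The images of the $M_j$ in the $d$-dimensional space $M/pM$ form an increasing chain. The chain starts from a nonzero subspace, and it is constant once two consecutive terms agree. So $M_{d-1}=M$ by Nakayama's lemma.

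Both observations also apply to $\mathscr E^\vee$ with the Frobenius $p(\Phi^{t})^{-1}$, which preserves the dual of the Dieudonn\'e crystal. Put $H_1=H^+$ and
\[
H_2=\big((H_1^\vee)^+\big)^\vee=\bigcap_{i<d}p^{-i}\Phi^iH_1 .
\]
Then $H_2$ is bounded. The first description gives $pH_2\subset\Phi H_2$. The second, together with $\Phi H_1\subset H_1$, gives $\Phi H_2\subset H_2$. So $H_2$ is a Dieudonn\'e crystal.

On a smooth variety over a perfect field, Dieudonn\'e crystals are anti-equivalent to $p$-divisible groups \cite[Main Theorem 1]{deJong}. Hence $H_2$ is the crystal of an abelian scheme $A'$ isogenous to $A$. Its Hodge bundle is a subbundle of $H^1_{\mathrm{dR}}(A'/Y)=\overline H_2$, and so has bounded degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Let $(Y,A)$ be as in the statement, and let $A'$ be given by Lemma~\ref{height}. By Zarhin's trick, $A''=(A'\times A'^\vee)^4$ has a principal polarization. Since $H^1_{\mathrm{dR}}(A'/Y)$ has degree zero, $\deg\omega_{A''}=8\deg\omega_{A'}$ is bounded. Moreover $V_\ell(A)$ is a summand of $V_\ell(A'')$.

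Fix $m\ge3$ prime to $p$, and put $G=\mathrm{GL}_{16h}(\mathbb Z/m)$. Let $\mathscr N$ be the fine moduli space of principally polarized abelian varieties of dimension $8h$ with a basis of the $m$-torsion. It is quasi-projective, and the determinant of its Hodge bundle is ample \cite[V.2]{FC}. The abelian scheme $A''$ is determined by a $G$-torsor $Y'\to Y$ together with an equivariant map $Y'\to\mathscr N$ of bounded degree. By the theory of Hilbert schemes, such data form a bounded family. So there is a scheme $S$ of finite type over $\Fp$, a family of genus $g$ curves over $S$, and an abelian scheme on its total space, such that every pair $(Y,A'')$ occurs as a fiber.

Let $S_0$ be an irreducible component of $S$ containing such a fiber. By the homotopy exact sequence, the Tate module has the same monodromy group, acting in the same representation, on all geometric fibers over $S_0$. So the geometric generic fiber carries an irreducible local system of geometric origin, of rank at most $r$, with infinite monodromy. By Theorem~\ref{main}, the image of $S_0$ in $M_{g,\Fp}$ has dimension at most $2g-5+\lfloor r^2/4\rfloor$. As $S$ has finitely many components, the theorem follows.
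\end{proof}

\end{document}
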